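\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\rd}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\bn}{\mathbf n}
\newcommand{\bh}{\mathbf h}
\newcommand{\be}{\mathbf e}
\newcommand{\bb}{\mathbf b}
\newcommand{\bv}{\mathbf v}
\newcommand{\by}{\mathbf y}
\newcommand{\bxi}{\bm\xi}
\newcommand{\bphi}{\bm\phi}
\newcommand{\btau}{\bm\tau}
\newcommand{\bbeta}{\bm\beta}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\fh}{\mathfrak h}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jU}{\langle x_U\rangle}
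\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Local energy decay and asymptotic stability\\ of magnetic skyrmions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the planar Landau--Lifshitz equation with Dzyaloshinskii--Moriya interaction near the explicit skyrmion of D\"oring and Melcher. Below the phase transition threshold found by Ibrahim and Shimizu, we prove that the skyrmion radiates small perturbations away, even without damping. The perturbation only has to be small in the energy space. No symmetry, additional decay or smoothness is assumed. We obtain an integrated local energy decay estimate with a polynomial rate, uniformly in the damping, for all classical solutions and for the global weak solutions that arise as their limits. Without damping, the solution converges locally in energy to a translated skyrmion outside a set of times of density zero. With damping, it converges in the full energy metric with no exceptional times. The estimate is false at and above the threshold.
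\end{abstract}

\section{Introduction}

The state of a thin chiral ferromagnet is a unit vector field $\bn:\R^2\to\mathbb S^2$. In this paper its energy is
\begin{equation}\label{energy}
E[\bn]=\int_{\R^2}\Big(\frac12|\nabla\bn|^2+\frac\kappa2(\bn-\be_3)\cdot\curl\bn+\frac\kappa2(1-n_3)^2\Big)dx,\qquad \kappa=4r^2,\quad r>0,
\end{equation}
where $\curl=\be_1\times\rd_1+\be_2\times\rd_2$. The three terms model exchange, the Dzyaloshinskii--Moriya (DM) interaction, and a balanced combination of applied field and anisotropy. This is the functional $E_4$ of \cite{IS}, with lengths measured in units of $2r$. The energy space $\cM_4$ consists of the maps with $\nabla\bn\in L^2$ and $\bn-\be_3\in L^4$. Its metric is $d(\bn,\mathbf m)=\|\bn-\mathbf m\|_{L^4}+\|\nabla(\bn-\mathbf m)\|_{L^2}$. For every $r$, the \emph{skyrmion}
\[
\bh(x)=\frac{(-2x_2,\ 2x_1,\ |x|^2-1)}{1+|x|^2}
\]
is a critical point of degree $-1$. D\"oring and Melcher \cite{DM} showed that it minimizes $E$ in its homotopy class if $r\le1$. Ibrahim and Shimizu \cite{IS} showed that it is not even a local minimizer if $r>1$.

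These results compare energies and leave open the fate of a perturbed skyrmion. The motion is governed by the Landau--Lifshitz equation
\begin{equation}\label{LL}
\rd_t\bn=\bn\times\btau-\alpha\btau,\qquad \btau=E'(\bn)-(\bn\cdot E'(\bn))\,\bn,
\end{equation}
where $E'(\bn)=-\Delta\bn+\kappa\curl\bn+\kappa(n_3-1)\be_3$ and $\alpha\in[0,1]$ is the damping. Our main interest is the case $\alpha=0$. Then \eqref{LL} is a Hamiltonian, energy-critical, quasilinear Schr\"odinger equation, and the skyrmion can recover its shape only by sending the excess energy to infinity.

We call a solution \emph{classical} if $\bn-\bh\in C([0,T_*);H^4)$. A \emph{weak} solution is a distributional solution in $L^\infty_{\rm loc}([0,\infty);\cM_4)\cap C([0,\infty);L^2_{\rm loc})$, with $\bn\times\Delta\bn$ read as $\rd_j(\bn\times\rd_j\bn)$. With $\jx=(1+|x|^2)^{1/2}$, we measure perturbations by
\[
e(\bxi)=|\nabla\bxi|^2+\jx^{-2}|\bxi|^2+|\bxi|^4,\qquad \cE(\bxi)=\int_{\R^2}e(\bxi)\,dx .
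\]
By H\"older's inequality, $\cE(\bn-\bh)$ is small if and only if $d(\bn,\bh)$ is small.

\begin{thm}\label{T1}
Let $0<r<1$. There are $\sigma\in(0,1]$ and $\eps_0,C>0$, depending only on $r$, with the following property. Let $\alpha\in[0,1]$, $\bn_0\in\cM_4$ and $\eps:=\cE(\bn_0-\bh)^{1/2}\le\eps_0$. Then there are a global weak solution $\bn$ of \eqref{LL} with $\bn(0)=\bn_0$ and a path $X(t)\in\R^2$ such that $\bxi(t,x)=\bn(t,x+X(t))-\bh(x)$ satisfies
\begin{gather}
\cE(\bxi(t))\le C\eps^2,\qquad |X(0)|\le C\eps,\qquad |X(t)-X(s)|\le C\eps|t-s|^{1/2},\label{orb}\\
\frac1T\int_{t_0}^{t_0+T}\!\!\int_{\R^2}\jx^{-\sigma}e(\bxi)\,dx\,dt\le C\eps^2\,T^{-\sigma/2}\label{decay}
\end{gather}
for all $s,t,t_0\ge0$ and $T\ge1$. If $\alpha>0$, then also $\cE(\bxi(t))\to0$ as $t\to\infty$.

Moreover, every classical solution with $\eps\le\eps_0$ satisfies \eqref{orb} and \eqref{decay} on its interval of existence.
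\end{thm}

The main assertion is \eqref{decay}. It says that the perturbation leaves every region that grows more slowly than $\sqrt t$.

\begin{cor}\label{C1}
Let $\bn$ be a global solution as in Theorem \ref{T1}, with $\alpha=0$.
\begin{itemize}
\item[(i)] Let $0<\gamma<\frac12$ and $\gamma'=\sigma(1-2\gamma)/4$. There is a set $\mathcal B$ of times with $|\mathcal B\cap[1,T]|\le CT^{1-\gamma'}$ for all $T\geq1$, such that
\[
\int_{|x|\le t^\gamma}e(\bxi(t))\,dx\le\eps^2t^{-\gamma'}\qquad\text{for all } t\in[1,\infty)\setminus\mathcal B .
\]
\item[(ii)] If $\bn$ is classical and its orbit is relatively compact in $\cM_4$ up to translations, then $\bn$ is a static translate of $\bh$. Thus there are no classical breathing, travelling or rotating skyrmions near $\bh$.
\end{itemize}
\end{cor}

Two limitations should be stated for $\alpha=0$. We do not prove that the exceptional times can be removed. We also do not prove that weak solutions are unique, or that classical solutions are global.

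The proof is a virial argument, and it has to overcome three obstacles. First, far from the core the DM term is a quadratic derivative nonlinearity that is critical in $L^2$. This norm is neither conserved nor controlled by the energy, so the term is not perturbative. We use it in full: the dilation derivative of the far-field energy is a sum of squares, up to a divergence, when $r<1$. Second, small energy does not keep $\bn$ pointwise close to $\bh$, and the area form of $\mathbb S^2$ has no global primitive with which to define a momentum density. We define the momentum as the area swept out by a smoothing homotopy from $\bn$ to $\bh$. Third, the core recoils. We therefore center each dyadic piece of the dilation field at the barycenter of the topological charge at its own scale.

The range of $r$ in Theorem \ref{T1} is exact.

\begin{thm}\label{T2}
Let $r\ge1$ and $\alpha=0$. There are no constants $\sigma\in(0,1]$ and $\eps_0,C>0$ such that every $\bn_0$ with $\eps\le\eps_0$ admits a global weak solution satisfying \eqref{orb} and \eqref{decay}.
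\end{thm}

So the static threshold of \cite{IS} is also the threshold for local energy decay. The endpoint $r=1$ is excluded although $\bh$ is still a minimizer there.

We now describe related work. The static theory goes back to \cite{Mel,DM,LM}. For \eqref{energy} and its perturbations see \cite{BRS,IS2,IMRS}, and for symmetry and uniqueness of minimizers see \cite{DMSS,Duan,Li}. For positive damping and small $r$, smooth solutions near $\bh$ and their conformal limit are studied in \cite{DM}. A local theory for the undamped equation with DM term is given in \cite{Sh}. The closest asymptotic stability results without damping are those of Ibrahim, Melcher and Shimizu \cite{IMS} and of Li, Wang and Zhao \cite{LWZ}, which concern one-dimensional domain walls. For planar Schr\"odinger maps, that is $\kappa=\alpha=0$, equivariant harmonic maps of degree at least three are asymptotically stable under equivariant perturbations \cite{GKT,GNT}. In degree one there is instability and blow-up \cite{BT,MRR,Per}. We know of no earlier decay result for the undamped flow near a two-dimensional chiral skyrmion, even under symmetry.

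Several of our tools have precedents. Virial proofs of local asymptotic stability in the energy space are developed in \cite{KMM}. Truncating a virial identity at a radius that depends on the time interval is used in \cite{ADM}. Moments of the topological density come from \cite{PT}. The smoothing rests on an observation of Schoen and Uhlenbeck \cite{SU}, and using it to fix a gauge is in the spirit of the caloric gauge \cite{Tao}.

Section \ref{S2} treats the Hessian and its nonlinear coercivity. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{S3} and \ref{S4}. Two technical lemmas are postponed to Section \ref{S5}.

\section{Hessian}\label{S2}

Except in Lemma \ref{L1} and Section \ref{S4}, we assume $0<r<1$. Unless indicated otherwise, constants depend only on $r$. We write $(\rho,\psi)$ for polar coordinates, and
\[
z=x_1+ix_2,\qquad x^\perp=(-x_2,x_1),\qquad D=\rd_1-i\rd_2,\qquad \bar D=\rd_1+i\rd_2,\qquad \la=2\jx^{-2}.
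\]
Repeated indices $j,k$ are summed over $1,2$. We fix a smooth radial $\chi$ with $\mathbf 1_{B_1}\le\chi\le\mathbf 1_{B_2}$.

A direct computation gives $E'(\bh)=\Lambda\bh$ with $\Lambda=2\la^2-\kappa\la$. Put
\[
\cL\bxi=-\Delta\bxi+G,\qquad G=\kappa\curl\bxi+\kappa\xi_3\be_3-\Lambda\bxi,\qquad \fh(\bxi)=|\nabla\bxi|^2+\bxi\cdot G .
\]
We call $\bxi\in H^4$ \emph{admissible} if $\bn=\bh+\bxi$ has unit length. In that case
\begin{equation}\label{constraint}
\bh\cdot\bxi=-\tfrac12|\bxi|^2,\qquad \bn\cdot\rd_j\bxi=-\bxi\cdot\rd_j\bh,\qquad \xi_3=-(\bh-\be_3)\cdot\bxi-\tfrac12|\bxi|^2 .
\end{equation}
Since $E$ is quadratic, we have $E'(\bn)=\Lambda\bn+\cL\bxi$ and, as in \cite[Lemma 1]{IS},
\begin{equation}\label{quad}
\bn\times\btau=\bn\times\cL\bxi,\qquad E[\bn]-E[\bh]=\frac12\int\fh(\bxi).
\end{equation}
Write $e=e(\bxi)$ and $\mu=|\bxi|+\jx^{-1}\le3$. From \eqref{constraint} and $|\nabla^l(\bh-\be_3)|\lesssim\jx^{-1-l}$ we get
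\begin{equation}\label{point}
\begin{gathered}
|\xi_3|\lesssim\mu|\bxi|\lesssim e^{1/2},\qquad |\nabla\xi_3|+|G_1|+|G_2|\lesssim\mu e^{1/2},\qquad |G_3|\lesssim e^{1/2},\\
|\bxi\cdot(\be_j\times\rd_k\bxi)|+|\fh(\bxi)|\lesssim e .
\end{gathered}
\end{equation}
We also note the identity
\begin{equation}\label{hel}
\bxi\cdot\curl\bxi=2\xi_3(\curl\bxi)_3+\dv(-\xi_2\xi_3,\ \xi_1\xi_3).
\end{equation}

For $\sigma\in[0,1]$ set
\[
w=\jx^{-\sigma},\qquad W=\int w\,e(\bxi),\qquad K=K(\bxi)=\int\jx^{-4}|\bxi|^2\le W .
\]
On a unit square $U$, the Sobolev inequality gives $\int_U|\bxi|^6\lesssim(\int_Ue)^{3/2}$ if $\cE(\bxi)\le1$. Hence
\begin{equation}\label{six}
\int w|\bxi|^6\lesssim\cE(\bxi)^{1/2}W,\qquad \int w\mu^2|\bxi|e^{1/2}\lesssim (KW)^{1/2}+\cE(\bxi)^{1/4}W .
\end{equation}
Finally, $\cX_\sigma$ is the Hilbert space with norm $\|u\|_\sigma^2=\int w(|\nabla u|^2+\jx^{-2}|u|^2)$. It embeds compactly in $L^2(\jx^{-4}dx)$, and $C_c^\infty$ is dense in it.

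\subsection{Moving frame}

The vectors $\mathbf f_j=\la^{-1}\rd_j\bh$ form a smooth orthonormal tangent frame, with $\bh\times\mathbf f_1=-\mathbf f_2$ and $|\nabla\mathbf f_j|\lesssim\jx^{-1}$. For a vector field $\bv$ we write $[\bv]=\bv\cdot\mathbf f_1+i\,\bv\cdot\mathbf f_2$. Then $[\bh\times\bv]=-i[\bv]$. The next lemma is the linearized form of the Bogomol'nyi factorization used in \cite{DM,IS}.

\begin{lem}\label{L1}
Let $r>0$, $\bphi\cdot\bh=0$ and $u=[\bphi]$. Then $[\cL\bphi]=Lu$, where
\begin{equation}\label{L}
L=-\Delta+(2-\kappa)i\la\rd_\psi+\la^2(\rho^2-1)=r^2A_1^*A_1+(1-r^2)A_2^*A_2,
\end{equation}
$A_1=D+\la\bar z=\la D\la^{-1}$ and $A_2=\bar D+\la z=\la\bar D\la^{-1}$. If $\bphi\in\cX_0$, then $\fh(\bphi)\in L^1$ and
\begin{equation}\label{form}
\int\fh(\bphi)=r^2\|A_1u\|_{L^2}^2+(1-r^2)\|A_2u\|_{L^2}^2 .
\end{equation}
\end{lem}

\begin{proof}
We have $(\rd_j\mathbf f_1\cdot\mathbf f_2)_j=-\la x^\perp$ and $(h_1,h_2)=\la x^\perp$. Also $[\be_j\times\bv]=-ih_j[\bv]$ for tangent $\bv$. So the terms of $[\cL\bphi]$ containing derivatives of $u$ are $-\Delta u+2i\la\rd_\psi u-\kappa i\la\rd_\psi u$. Differentiating $E'(\bh)=\Lambda\bh$ gives $[\cL\rd_j\bh]=0$, so $u=\la$ and $u=i\la$ are annihilated. The zero-order term is therefore multiplication by $\Delta\la/\la=\la^2(\rho^2-1)$. The factorization follows from
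\[
A_1^*A_1=-\Delta-2i\la\rd_\psi+\la^2(\rho^2-1),\qquad A_2^*A_2=-\Delta+2i\la\rd_\psi+\la^2(\rho^2-1).
\]
Since $\phi_3=-(\bh-\be_3)\cdot\bphi$, both sides of \eqref{form} are bounded quadratic forms in $u\in\cX_0$. They agree on $C_c^\infty$.
\end{proof}

For $0<r<1$, the right side of \eqref{form} vanishes only if $u\in\C\la$.

\subsection{Nonlinear coercivity}

The following lemma requires no smallness.

\begin{lem}\label{L2}
For admissible $\bxi$ and every bounded Lipschitz function $f\ge0$,
\[
\int f\,\fh(\bxi)\ge c\int fe-C\int\jx|\nabla f|\,e-C\int f\big(\jx^{-4}|\bxi|^2+|\bxi|^6\big).
\]
\end{lem}

\begin{proof}
In this proof, $\equiv$ denotes equality up to terms $O(\mu^2|\bxi|e^{1/2})$ and divergences of vector fields of size $O(|\bxi|e^{1/2})$. Such fields are integrable and are $O(\jx e)$. Put
\[
\zeta=\xi_2+i\xi_1,\quad \zeta_0=h_2+ih_1=\la\bar z,\quad p=\re(\bar\zeta_0\zeta)+\tfrac12|\zeta|^2,\quad q=2\zeta_0\zeta+\zeta^2 .
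\]
Then $(\curl\bxi)_3=\re\bar D\zeta$ and $-\Lambda=2r^2|\zeta_0|^2+O(\jx^{-4})$. By \eqref{constraint}, $\xi_3=-p+O(\mu^2|\bxi|)$. So \eqref{hel} gives
\[
\fh\equiv|\nabla\xi_3|^2+|\nabla\zeta|^2+r^2\big(-8p\re\bar D\zeta+4p^2+2|\zeta_0|^2|\zeta|^2\big).
\]
Using $D\zeta_0=-\zeta_0^2$ and $\bar D\zeta_0=\la^2$, one checks by expanding that
\begin{align*}
2\re(\bar qD\zeta)+|q|^2={}&-8p\re\bar D\zeta+4p^2+2|\zeta_0|^2|\zeta|^2-4\la^2|\zeta|^2\\
&+\re\bar D\big(2|\zeta|^2\zeta+4\zeta_0|\zeta|^2+2\bar\zeta_0\zeta^2\big).
\end{align*}
Moreover $|D\zeta|^2-|\nabla\zeta|^2=\rd_1\im(\bar\zeta\rd_2\zeta)-\rd_2\im(\bar\zeta\rd_1\zeta)\equiv0$. Therefore
\begin{equation}\label{squares}
\fh\equiv|\nabla\xi_3|^2+(1-r^2)|\nabla\zeta|^2+r^2|D\zeta+q|^2\ \ge\ c\,(|\nabla\bxi|^2+|q|^2).
\end{equation}

The slowly decaying tail of $\bh$ now yields a Hardy inequality. We have $Dq=-2\zeta_0^2\zeta+2(\zeta_0+\zeta)D\zeta$ and $|\zeta_0+\zeta||\zeta|\le|q|+|\zeta_0||\zeta|$. Hence
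\[
D\Big(\frac{z^2}{\jx^2}\,q\,\bar\zeta\Big)=-\frac{8\rho^4}{\jx^6}|\zeta|^2+O\Big(|q||\nabla\zeta|+\frac{|\zeta|}{\jx}\big(|\nabla\zeta|+|q|\big)\Big).
\]
By Young's inequality, $\jx^{-2}|\zeta|^2$ is at most $C(|\nabla\zeta|^2+|q|^2+\jx^{-4}|\zeta|^2)$ plus a divergence of the allowed kind. Also $|\zeta|^4\lesssim|q|^2+\jx^{-2}|\zeta|^2$ and $\mu^2\xi_3^2\equiv0$. Together with \eqref{squares}, this gives $\fh\ge ce$ up to terms $\equiv0$. For any $\eta>0$,
\[
\mu^2|\bxi|e^{1/2}\le\eta e+C_\eta(\jx^{-4}|\bxi|^2+|\bxi|^6).
\]
Take $\eta$ small, multiply by $f$ and integrate.
\end{proof}

\begin{lem}\label{L3}
Let $\bxi$ be admissible with $\cE(\bxi)$ sufficiently small, and suppose that $u=[\bxi]$ satisfies
\begin{equation}\label{ortho}
\int\chi\la\,u=0 .
\end{equation}
Then $E[\bh+\bxi]-E[\bh]\ge c\,\cE(\bxi)$.
\end{lem}

\begin{proof}
Otherwise there are such $\bxi_l$ with $0<\cE(\bxi_l)\to0$ for which $\bphi_l=\bxi_l/\cE(\bxi_l)^{1/2}$ satisfies $\limsup\int\fh(\bphi_l)\le0$. A subsequence converges weakly in $\cX_0$ to some $\bphi$. The limit is tangent by \eqref{constraint}, and $[\bphi]$ satisfies \eqref{ortho}. Lemma \ref{L2} with $f=1$ and \eqref{six} give $K(\bphi)>0$.

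Given $\eta>0$, take a compactly supported logarithmic cutoff $0\le\tilde\chi\le1$ with $\tilde\chi=1$ on $B_{1/\eta}$ and $\jx|\nabla\tilde\chi|\le\eta$. Lemma \ref{L2} gives $\liminf\int(1-\tilde\chi)\fh(\bphi_l)\ge-C\eta$. By weak lower semicontinuity, $\int\tilde\chi\,\fh(\bphi)\le C\eta$. Letting $\eta\to0$ and using \eqref{form}, we find $[\bphi]\in\C\la$. Then \eqref{ortho} forces $\bphi=0$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S3}

Until Section \ref{S3.7}, $\bn$ is a classical solution and $\eps$ is small. The exponent $\sigma$ will be fixed in Section \ref{S3.5}. For now we only assume
\begin{equation}\label{sigma}
0<\sigma\le\min(1,\nu),\qquad \nu:=4r\sqrt{1-r^2}.
\end{equation}

\subsection{Modulation}

By the implicit function theorem there is a $C^1$ path $X(t)$, with $|X(0)|\lesssim\eps$, such that $\bxi=\bn(t,\cdot+X(t))-\bh$ satisfies \eqref{ortho}. The path continues as long as $\cE(\bxi)$ stays small. Since $\frac d{dt}E[\bn]=-\alpha\|\btau\|_{L^2}^2$, Lemma \ref{L3}, \eqref{quad}, \eqref{point} and a continuity argument show that $X$ exists on all of $[0,T_*)$, and that
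\begin{equation}\label{apriori}
\cE(\bxi(t))\lesssim E[\bn(t)]-E[\bh]\lesssim\eps^2,\qquad \alpha\int_0^{T_*}\|\btau\|_{L^2}^2\,dt\lesssim\eps^2 .
\end{equation}
If $\eps=0$, then $\bn\equiv\bh$, so we assume $\eps>0$.

In the moving coordinates, $\rd_t\bxi=\bn\times\btau-\alpha\btau+\dot X\cdot\nabla(\bh+\bxi)$. The normal part of $\bxi$ is $-\frac12|\bxi|^2\bh$, and $\bxi\times\Delta\bxi=\rd_j(\bxi\times\rd_j\bxi)$. So \eqref{quad} and Lemma \ref{L1} give, on any ball $B$ and with $u=[\bxi]$,
\begin{equation}\label{static}
\|i[\bn\times\btau]-Lu\|_{H^{-2}(B)}\le C_B\|\bxi\|_{H^1(B)}^2\le C_B\,\eps W^{1/2}.
\end{equation}
Consequently
\begin{equation}\label{ueq}
i\rd_tu=Lu+i(\dot X_1+i\dot X_2)\la+\mathcal R,\qquad \|\mathcal R\|_{H^{-2}(B)}\le C_B\big(\eps W^{1/2}+\eps|\dot X|+\alpha\|\btau\|_{L^2}\big).
\end{equation}
Testing with $\chi\la$ and using \eqref{ortho}, we obtain
\begin{equation}\label{Xdot}
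|\dot X|\lesssim K^{1/2}+\eps W^{1/2}+\alpha\|\btau\|_{L^2}.
\end{equation}

\subsection{Absence of trapped modes}

\begin{lem}\label{L4}
For every $\eta>0$ there are a ball $B$ and a constant $C_\eta$, depending also on $\sigma$, such that
\[
K(u)\le\eta\|u\|_\sigma^2+C_\eta\|(L-\omega)u-c\la\|_{H^{-2}(B)}^2
\]
for all $\omega\in\R$, all $c\in\C$ and all $u\in\cX_\sigma$ satisfying \eqref{ortho}.
\end{lem}

\begin{proof}
Otherwise there are $u_l,\omega_l,c_l$ with $K(u_l)=1$, $\|u_l\|_\sigma^2\le1/\eta$ and $(L-\omega_l)u_l-c_l\la\to0$ in distributions. Along a subsequence, $u_l\rightharpoonup u$ in $\cX_\sigma$, where $K(u)=1$ and \eqref{ortho} holds. Testing with $\chi\la$ shows that $c_l$ is bounded. Then $\omega_l$ is bounded, because $u\ne0$. In the limit, $(L-\omega)u=c\la$.

If $\omega\neq0$, put $v=u+c\la/\omega$. If $\omega=0$, test with $\chi(x/R)\la$. The function $L(\chi(\cdot/R)\la)$ is $O(R^{-4})$ and supported in $B_{2R}$, while $\int_{B_{2R}}|u|=O(R^{2+\sigma/2})$. Letting $R\to\infty$ gives $c=0$, and we put $v=u$. In both cases $v\in\cX_\sigma$ is smooth and $Lv=\omega v$.

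Each Fourier mode $v_m(\rho)e^{im\psi}$ lies in $\cX_\sigma$ and solves the same equation. By \eqref{L}, for large $\rho$,
\[
-v_m''-\frac{v_m'}\rho+\Big(\frac{\nu_m^2}{\rho^2}+O_m(\rho^{-4})\Big)v_m=\omega v_m,\qquad \nu_m^2=r^2(m+2)^2+(1-r^2)(m-2)^2\ge\nu^2 .
\]
We use the standard asymptotics of this ODE, which also hold after one differentiation. If $\omega>0$, then $\sqrt\rho\,v_m=c_+e^{i\sqrt\omega\rho}+c_-e^{-i\sqrt\omega\rho}+o(1)$. Since $\sigma\le1$, membership in $\cX_\sigma$ forces $c_\pm=0$, and so $v_m=0$.

If $\omega\le0$, there is a basis of solutions behaving like $\rho^{-1/2}e^{\pm\sqrt{-\omega}\rho}$, or like $\rho^{\pm\nu_m}$ when $\omega=0$. The growing one is not in $\cX_\sigma$, by \eqref{sigma}. Hence $\tilde v=v_me^{im\psi}$ decays, and integration by parts gives
\[
r^2\|A_1\tilde v\|_{L^2}^2+(1-r^2)\|A_2\tilde v\|_{L^2}^2\le0 .
\]
Thus $v\in\C\la$ in all cases. So $u\in\C\la$, and \eqref{ortho} gives $u=0$, a contradiction.
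\end{proof}

\begin{prop}\label{P1}
Let $\eta>0$. If $\eps$ is small in terms of $\eta$ and $\sigma$, then for every compact interval $I\subset[0,T_*)$ and every $t$,
\[
\int_IK\,dt\le\eta\int_IW\,dt+C_{\eta,\sigma}\,\eps^2,\qquad K(t)\le\eta W(t)+C_{\eta,\sigma}\|\btau(t)\|_{L^2}^2 .
\]
\end{prop}

\begin{proof}
We have $\|u\|_\sigma^2\lesssim W$. Since $|\bxi|^2=|u|^2+\frac14|\bxi|^4\le|u|^2+\frac18(|\bxi|^2+|\bxi|^6)$, \eqref{six} gives $K\lesssim K(u)+\eps W$. The second inequality now follows from \eqref{static} and Lemma \ref{L4} with $\omega=c=0$.

For the first, let $\vartheta(t)=\min(1,\operatorname{dist}(t,\R\setminus I))$. Multiply \eqref{ueq} by $\vartheta$ and take the Fourier transform in time, which preserves \eqref{ortho}. Apply Lemma \ref{L4} with a parameter $\eta'$ at each frequency $\omega$. Plancherel's theorem gives
\[
\int\vartheta^2K(u)\,dt\le\eta'\int\vartheta^2\|u\|_\sigma^2\,dt+C_{\eta'}\int\|\vartheta\mathcal R+i\vartheta'u\|_{H^{-2}(B)}^2\,dt .
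\]
By \eqref{apriori}, \eqref{ueq} and \eqref{Xdot}, the last integral is at most $C_B\eps^2(1+\int_IW)$. The part of $I$ where $\vartheta<1$ has length at most $2$, and $K\lesssim\eps^2$ there. Choose $\eta'$ small, and then $\eps$ small.
\end{proof}

\subsection{The center at each scale}

In Sections 3.3--3.6 we return to the original coordinates. The symbols $\bh$, $\jx$ and $w$ now stand for their translates by $X(t)$, and $\bxi=\bn-\bh$. In estimates at a fixed time we take $X(t)=0$.

On $\R^3\setminus\{0\}$ consider the closed two-form $\Omega_{\by}(\bv,\bv')=|\by|^{-3}\,\by\cdot(\bv\times\bv')$. For $\bv$ tangent at $\bn$ and any vector $F$,
\begin{equation}\label{sympl}
\Omega_{\bn}(\bn\times F,\bv)=-F\cdot\bv .
\end{equation}

\begin{lem}\label{L5}
For each $R\ge1$ there is a $C^1$ path $Y_R$ with
\[
|Y_R-X|\lesssim\eps R,\qquad |\dot Y_R|\lesssim\eps R^{-1}+\alpha\|\btau\|_{L^2}.
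\]
\end{lem}

\begin{proof}
Let $J(\bn)=\Omega_{\bn}(\rd_1\bn,\rd_2\bn)$. Then $J(\bh)=-\la^2$ and $\|J(\bn)-J(\bh)\|_{L^1}\lesssim\eps$. With $f(x)=x\chi(x)$, we define $Y_R$ by
\[
\int f\Big(\frac{x-Y_R}R\Big)J(\bn)\,dx=0 .
\]
To see that this is possible, consider $\Theta(y)=\int f(x/R-y)J(\bh)\,dx$. It is bounded in $C^2$ uniformly in $R$, and $\Theta(0)=0$. Its derivative at $0$ is the identity times
\[
-\frac12\int\chi(x/R)\,x\cdot\nabla\la^2\ \ge\ -\frac12\int_{B_1}x\cdot\nabla\la^2>0 .
\]
Replacing $J(\bh)$ by $J(\bn)$ changes $\Theta$ by $O(\eps)$ in $C^2$. So there is a unique small zero $y=O(\eps)$, and $Y_R=X+Ry$ is $C^1$ in time. Moreover $|\dot Y_R|\lesssim R\,|\int f((x-Y_R)/R)\,\rd_tJ(\bn)|$.

Let $\tilde f$ be a component of $f((x-Y_R)/R)$ and $V=(-\rd_2\tilde f,\rd_1\tilde f)$. Since $\Omega$ is closed, \eqref{LL} and \eqref{sympl} give
\[
\int\tilde f\,\rd_tJ(\bn)=-\int\Omega_{\bn}(\rd_t\bn,V\cdot\nabla\bn)=\int E'(\bn)\cdot(V\cdot\nabla\bn)+O(\alpha R^{-1}\|\btau\|_{L^2}).
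\]
As $\dv V=0$, the last integral equals $\int\rd_jV_k\,\Sigma_{jk}(\bn)$, where
\[
\Sigma_{jk}(\bn)=\rd_j\bn\cdot\rd_k\bn+\frac\kappa2(\bn-\be_3)\cdot(\be_j\times\rd_k\bn).
\]
The integral vanishes when $\bn$ is replaced by the critical point $\bh$. Because $n_3-1=-\frac12|\bn-\be_3|^2$, the second term of $\Sigma$ is trilinear in $(\bn-\be_3,\bn-\be_3,\nabla\bn)$. Hence
\begin{equation}\label{stress}
|\Sigma(\bn)-\Sigma(\bh)|\lesssim e+\jx^{-2}e^{1/2},
\end{equation}
which has integral $O(\eps)$. Since $|\nabla V|\lesssim R^{-2}$, the lemma follows.
\end{proof}

By \eqref{apriori}, $\alpha\int_s^t\|\btau\|_{L^2}\lesssim\eps|t-s|^{1/2}$. For $|t-s|\ge1$, Lemma \ref{L5} with $R=|t-s|^{1/2}$ therefore gives $|X(t)-X(s)|\lesssim\eps|t-s|^{1/2}$. For $|t-s|\le1$ the same bound follows from \eqref{Xdot}. This proves \eqref{orb}.

\subsection{The virial functional}

\emph{The vector field.} Fix $R=2^N$ with $N\ge0$ an integer. For $0\le l\le N$ put $c_l=2^{-\sigma l}$ and $\chi_l=\chi(2^{-l}(x-Y_{2^l}))$. Set $\chi_{-1}=0$ and $c_{N+1}=0$, and define
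\[
a=\sum_{l=0}^Nc_l(\chi_l-\chi_{l-1})(x-Y_{2^l}),\qquad \Phi=\sum_{l=0}^Nc_l(\chi_l-\chi_{l-1})=\sum_{l=0}^N(c_l-c_{l+1})\chi_l .
\]
Both are supported in $\jx\lesssim R$. By Lemma \ref{L5}, $\jx$ is comparable to $2^l$ on the supports of $\chi_l-\chi_{l-1}$ and $\nabla\chi_l$. Also $0\le c_l-c_{l+1}\le\sigma c_l$ for $l<N$, and $a-\Phi x=-\sum c_l(\chi_l-\chi_{l-1})Y_{2^l}$. These facts give, uniformly in $\sigma$ and $R$,
\begin{gather}
0\le\Phi\lesssim w\lesssim\Phi+R^{-\sigma},\qquad \jx^{-1}|a|+|\nabla a|+\jx|\nabla^2a|\lesssim w,\label{a1}\\
\jx^{-1}|a-\Phi x|+|\nabla a-\Phi\,\mathrm{Id}|+\jx\big(|\nabla^2a|+|\nabla\Phi|\big)\lesssim(\sigma+\eps)w+R^{-\sigma},\label{a2}\\
|\rd_ta|\lesssim w\big(\eps\jx^{-1}+\alpha\|\btau\|_{L^2}\big).\label{a3}
\end{gather}

\emph{The homotopy.} Let $P_s$ be convolution with $\varrho_s=s^{-2}\varrho(\cdot/s)$, where $\varrho\in C_c^\infty(B_1)$ is radial, nonnegative and of integral one. Let $P_0=\mathrm{Id}$. Put
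\[
\delta=\eps^{1/4},\quad \bbeta=P_\delta\bxi,\quad \by=\bh+S_s\bxi,\quad S_s=\begin{cases}P_s,&0\le s\le\delta,\\(1+\delta-s)P_\delta,&\delta\le s\le1+\delta.\end{cases}
\]
Thus $\by$ moves from $\bn$ to $\bh$, first by smoothing and then along a segment.

Tile the plane by unit squares $U$ with centers $x_U$, and let $U^*$ be the concentric square of side $5$. Write $w_U=w(x_U)$ and $e_U=\int_{U^*}e$. Then $\sum w_Ue_U\lesssim W$ and $\sum e_U\lesssim\eps^2$. The next lemma, proved in Section \ref{S5}, replaces the missing $L^\infty$ smallness of $\bxi$.

\begin{lem}\label{L6}
Let $C_s=\rd_jP_s(\bn\otimes\rd_j\bxi)-\by\otimes\Delta P_s\bxi$ for $0<s\le\delta$. With $\|\cdot\|=\|\cdot\|_{L^2(U)}$, the following hold.
\begin{itemize}
\item[(a)] $|\bbeta|\lesssim\delta$, and $\big||\by|-1\big|\lesssim\delta$ for $0\le s\le1+\delta$.
\item[(b)] $\|\rd_sP_s\bxi\|^2\lesssim e_U$ for $s\le\delta$, and $\int_0^\delta\big(s^{-1}\|\rd_sP_s\bxi\|^2+s\|\Delta P_s\bxi\|^2\big)ds\lesssim e_U$.
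\item[(c)] $\int_0^\delta s\|C_s\|^2ds\lesssim\delta^2e_U$.
\item[(d)] $\|P_\delta(\bn\otimes\rd_j\bxi)-\bh\otimes\rd_j\bbeta\|^2\lesssim\delta^2e_U$.
\end{itemize}
\end{lem}

In particular $\|\rd_s\by\|_{L^2(U)}\lesssim\jU e_U^{1/2}$ along the whole homotopy. Below, $\iint$ denotes integration over $(s,x)\in[0,1+\delta]\times\R^2$. With $\bb=a\cdot\nabla\bh$ and $g=\frac12\dv a$, define
\begin{align*}
M[a]&=\iint\Omega_{\by}(\rd_s\by,a\cdot\nabla\by)+\int\Omega_{\bh}(\bxi,a\cdot\nabla\bh),\\
\cV(\bv)&=\int\big(\Omega_{\bh}(\bv,\bb)-\Omega_{\bn}(\bv,a\cdot\nabla\bn)\big)-2\iint g\,\Omega_{\by}(\rd_s\by,S_s\bv).
\end{align*}

\begin{lem}\label{L7}
We have $|M[a]|\lesssim R^{2-\sigma}\eps^2$ and $|\cV(\bv)|\lesssim R^{1-\sigma/2}W^{1/2}\|\bv\|_{L^2}$. Moreover,
\[
\Big|\frac d{dt}M[a]-\cV(\bn\times\btau)\Big|\lesssim\eps W+\big(\sigma^{-1/2}|\dot X|+\alpha R^{1-\sigma/2}\|\btau\|_{L^2}\big)W^{1/2}.
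\]
\end{lem}

\begin{proof}
The second term of $M[a]$ equals $-\iint\Omega_{\bh}(\rd_s\by,a\cdot\nabla\bh)$. The combined integrand is therefore $O\big(|a||\rd_s\by|(|\nabla S_s\bxi|+|S_s\bxi||\nabla\bh|)\big)$. So for any compactly supported vector field $\tilde a$,
\begin{equation}\label{Mbound}
|M[\tilde a]|\lesssim\sum_U\|\tilde a\|_{L^\infty(U)}\jU\,e_U .
\end{equation}
With \eqref{a1} this gives the first bound. In the same way,
\[
|\cV(\bv)|\lesssim\sum_{\jU\lesssim R}w_U\jU\,e_U^{1/2}\|\bv\|_{L^2(U^*)},
\]
which gives the second.

The map $\by$ is continuous and piecewise $C^1$ in $(s,t,x)$. Since $\Omega$ is closed,
\[
\rd_t\big(\Omega_{\by}(\rd_s\by,\rd_j\by)\big)=\rd_s\big(\Omega_{\by}(\rd_t\by,\rd_j\by)\big)+\rd_j\big(\Omega_{\by}(\rd_s\by,\rd_t\by)\big)
\]
in distributions. Apart from the term with $\rd_ta$, the derivative of the first part of $M[a]$ is thus
\[
\int\big(\Omega_{\bh}(\rd_t\bh,\bb)-\Omega_{\bn}(\rd_t\bn,a\cdot\nabla\bn)\big)-2\iint g\,\Omega_{\by}\big(\rd_s\by,\ S_s\rd_t\bn+(1-S_s)\rd_t\bh\big).
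\]
That of the second part is $\int\Omega_{\bh}(\rd_t\bn-\rd_t\bh,\bb)+O(|\dot X|\int w\jx^{-2}|\bxi|)$. The two terms $\Omega_{\bh}(\rd_t\bh,\bb)$ cancel. As $|\rd_t\bh|\lesssim|\dot X|\jx^{-2}$, we obtain
\[
\frac d{dt}M[a]=\cV(\bn\times\btau)-\alpha\cV(\btau)+M[\rd_ta]+O\Big(|\dot X|\sum_Uw_U\jU^{-1}e_U^{1/2}\Big).
\]
The last sum is $O(\sigma^{-1/2}W^{1/2})$, and $M[\rd_ta]$ is estimated by \eqref{a3} and \eqref{Mbound}.
\end{proof}

\subsection{Positivity of the virial}\label{S3.5}

\begin{prop}\label{P2}
If $\sigma$ and $\eps$ are small in terms of $r$, then
\[
\cV(\bn\times\btau)\ge cW-CK-CR^{-\sigma}\eps^2 .
\]
\end{prop}

\begin{proof}
We write $\approx$ for equality up to
\[
O\big((\sigma+\delta)W+(KW)^{1/2}+R^{-\sigma}\eps^2\big).
\]
By \eqref{six}, integrands of size $w\mu^2|\bxi|e^{1/2}$ may be dropped. So may $e$ times the left side of \eqref{a2}. We will show that
\begin{equation}\label{goal}
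\cV(\bn\times\btau)\approx\int\Phi\,\fh(\bxi).
\end{equation}
The proposition then follows from Lemma \ref{L2} with $f=\Phi$, together with \eqref{six}, \eqref{a1} and \eqref{a2}.

Put $F=\cL\bxi=-\Delta\bxi+G$, so that $\bn\times\btau=\bn\times F$. Split $\cV(\bn\times F)=I_0+I_1+I_2$. Here $I_0$ is the single integral, and $I_1$, $I_2$ are the parts $s\le\delta$ and $s\ge\delta$ of the double integral.

\medskip
\emph{Step 1: the term $I_0$.} We have $\Omega_{\bh}(\bn\times F,\bb)=(\bxi\cdot\bb)(\bh\cdot F)-(\bh\cdot\bn)(F\cdot\bb)$. With \eqref{sympl} and \eqref{constraint}, this gives
\[
I_0=\int F\cdot(a\cdot\nabla\bxi+Z),\qquad Z=\tfrac12|\bxi|^2\bb+(\bxi\cdot\bb)\bh .
\]
Integrating by parts and using \eqref{a2}, \eqref{point} and \eqref{hel}, we find
\begin{align*}
-\int\Delta\bxi\cdot(a\cdot\nabla\bxi)&=\int\big(\rd_ja_k\,\rd_j\bxi\cdot\rd_k\bxi-g|\nabla\bxi|^2\big)\approx0,\\
\int\curl\bxi\cdot(a\cdot\nabla\bxi)&=\int\big(\tfrac12\rd_ja_k\,\bxi\cdot(\be_j\times\rd_k\bxi)-g\,\bxi\cdot\curl\bxi\big)\approx-\int\Phi\,\xi_3(\curl\bxi)_3,\\
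\int\xi_3\,a\cdot\nabla\xi_3&=-\int g\,\xi_3^2\approx-\int\Phi\,\xi_3^2,\\
-\int\Lambda\bxi\cdot(a\cdot\nabla\bxi)&\approx\frac12\int\Phi\,(2\Lambda+x\cdot\nabla\Lambda)|\bxi|^2\approx0 .
\end{align*}
The last line uses $2\Lambda+x\cdot\nabla\Lambda=O(\jx^{-4})$. Since $\int\Phi\Lambda\xi_3^2\approx0$, it follows that $\int F\cdot(a\cdot\nabla\bxi)\approx-\int\Phi\,\xi_3G_3$.

Next, $|\bb|+\jx|\nabla\bb|\lesssim w\jx^{-1}$. In $\rd_j\bxi\cdot\rd_jZ$ the two terms with two derivatives of $\bxi$ combine, and \eqref{constraint} gives
\[
\rd_j\bxi\cdot\rd_jZ=(\rd_j\bxi\cdot\bb)(\bn\cdot\rd_j\bxi)+O(w\jx^{-2}|\bxi||\nabla\bxi|)=O(w\mu^2|\bxi|e^{1/2}).
\]
Also $G\cdot Z=G_3\,\bxi\cdot\bb+O(w\mu^2|\bxi|e^{1/2})$. By \eqref{a2} we may replace $\bb$ here by $\Phi\,x\cdot\nabla\bh$, and $x\cdot\nabla\bh=-(\bh-\be_3)+O(\jx^{-2})$. Using \eqref{constraint} once more,
\begin{equation}\label{I0}
I_0\approx-\int\Phi\,G_3\big(\xi_3+(\bh-\be_3)\cdot\bxi\big)=\frac12\int\Phi\,G_3|\bxi|^2 .
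\end{equation}

\emph{Step 2: the term $I_1$.} Write
\[
\bn\times F=-\rd_j(\bn\times\rd_j\bxi)+\Gamma,\qquad \Gamma=\rd_j\bh\times\rd_j\bxi+\bn\times G .
\]
By \eqref{point} and $|\bn\times\be_3|\lesssim\mu$, we have $|\Gamma|\lesssim\mu e^{1/2}$. By Lemma \ref{L6}(b), $\Gamma$ contributes $O(\delta W)$ to $I_1$. So
\[
I_1\approx2\int_0^\delta\!\!\int g\,|\by|^{-3}(\by\times\rd_s\by)\cdot\rd_jP_s(\bn\times\rd_j\bxi).
\]
The antisymmetric part and the trace of $C_s$ give, by \eqref{constraint},
\[
\rd_jP_s(\bn\times\rd_j\bxi)=\by\times\Delta P_s\bxi+O(|C_s|),\qquad \by\cdot\Delta P_s\bxi=-P_s\rd_j(\bxi\cdot\rd_j\bh)+O(|C_s|).
\]
Here $\|P_s\rd_j(\bxi\cdot\rd_j\bh)\|_{L^2(U)}\lesssim e_U^{1/2}$. Now use
\[
(\by\times\rd_s\by)\cdot(\by\times\Delta P_s\bxi)=|\by|^2\,\rd_s\by\cdot\Delta P_s\bxi-(\by\cdot\rd_s\by)(\by\cdot\Delta P_s\bxi).
\]
Lemma \ref{L6}(a)--(c), the Cauchy--Schwarz inequality in $(s,x)$ and an integration by parts yield
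\begin{equation}\label{I1}
I_1\approx2\int_0^\delta\!\!\int g\,\rd_sP_s\bxi\cdot\Delta P_s\bxi\approx-\int_0^\delta\frac d{ds}\int g|\nabla P_s\bxi|^2=\int g\big(|\nabla\bxi|^2-|\nabla\bbeta|^2\big).
\end{equation}

\emph{Step 3: the term $I_2$.} On the segment, $\by=\bh+\theta\bbeta$ with $\theta\in[0,1]$, $\rd_s\by=-\bbeta$ and $S_s=\theta P_\delta$. Put $m=\int_0^12\theta|\bh+\theta\bbeta|^{-3}d\theta$. Then $m=1+O(\delta)$, $|\nabla m|\lesssim|\nabla\bbeta|+|\bbeta||\nabla\bh|$, and
\[
I_2=\int\rd_j(gm\,\bh\times\bbeta)\cdot P_\delta(\bn\times\rd_j\bxi)+\int gm\,(\bh\times\bbeta)\cdot P_\delta\Gamma=:I_2'+I_2''.
\]
We have
\[
\rd_j(gm\,\bh\times\bbeta)=g\,\bh\times\rd_j\bbeta+O\big(\delta w|\nabla\bbeta|+w\jx^{-2}|\bbeta|+|\nabla g||\bbeta|\big).
\]
By Lemma \ref{L6}(d) and \eqref{a2}, $I_2'\approx\sum_j\int g|\bh\times\rd_j\bbeta|^2$. The trace in Lemma \ref{L6}(d) and \eqref{constraint} give $\int w|\bh\cdot\rd_j\bbeta|^2\lesssim K+\delta^2W$. Hence $I_2'\approx\int g|\nabla\bbeta|^2$.

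For $I_2''$, the H\"older and Sobolev inequalities give
\[
\int_U|\bbeta||P_\delta\Gamma|\lesssim\|\bxi\|_{L^4(U^*)}\|\mu\|_{L^4(U^*)}\,e_U^{1/2}\lesssim\big(\|\bxi\|_{L^4(U^*)}^2+\jU^{-1}\|\bxi\|_{H^1(U^*)}\big)e_U^{1/2}\lesssim e_U .
\]
So $m$ may be replaced by $1$. We then move $P_\delta$ to the other factor. By \eqref{a1},
\[
\|P_\delta(g\,\bh\times\bbeta)-g\,\bh\times\bxi\|_{L^2(U)}\lesssim\delta\,w_U\,e_U^{1/2},
\]
and therefore $I_2''\approx\int g\,(\bh\times\bxi)\cdot\Gamma$. Since $\bh\cdot\bn=1-\frac12|\bxi|^2$ and $\bxi\cdot\bn=\frac12|\bxi|^2$,
\begin{align*}
(\bh\times\bxi)\cdot\Gamma&=(\bh\cdot\bn)(\bxi\cdot G)-(\bh\cdot G)(\bxi\cdot\bn)+O(\jx^{-2}|\bxi||\nabla\bxi|)\\
&=\bxi\cdot G-\tfrac12|\bxi|^2G_3+O(\mu^2|\bxi|e^{1/2}).
\end{align*}
Combining this with \eqref{I1}, and replacing $g$ by $\Phi$, we get
\[
I_1+I_2\approx\int\Phi\big(|\nabla\bxi|^2+\bxi\cdot G-\tfrac12|\bxi|^2G_3\big).
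\]
The last term cancels against \eqref{I0}, and \eqref{goal} follows.
\end{proof}

We now fix $\sigma=\sigma(r)$ so that \eqref{sigma} and Proposition \ref{P2} hold.

\subsection{Decay for classical solutions}\label{S3.6}

Lemma \ref{L7}, Proposition \ref{P2}, \eqref{Xdot} and Young's inequality give, for small $\eps$,
\[
cW\le\frac d{dt}M[a]+C\big(K+R^{-\sigma}\eps^2+\alpha^2R^{2-\sigma}\|\btau\|_{L^2}^2\big).
\]
Integrate over $I=[t_0,t_0+T]$ and use \eqref{apriori}. The integral of $K$ is absorbed by Proposition \ref{P1} with $\eta=c/(2C)$. We obtain
\[
\int_IW\,dt\lesssim\eps^2\big(R^{2-\sigma}+TR^{-\sigma}\big).
\]
Choosing $R$ comparable to $T^{1/2}$ proves \eqref{decay}.

Now suppose that $\alpha>0$ and $T_*=\infty$. Proposition \ref{P2}, the bound on $\cV$ in Lemma \ref{L7} and the second inequality of Proposition \ref{P1} give $W\lesssim R^{-\sigma}+R^{2-\sigma}\|\btau\|_{L^2}^2$ for every dyadic $R\ge1$. Since also $W\lesssim1$, we get $W\lesssim\|\btau\|_{L^2}^\sigma$. By \eqref{apriori}, for each $T\ge2$ there is $t\in[\sqrt T,T]$ with $t\|\btau(t)\|_{L^2}^2\lesssim(\alpha\log T)^{-1}$. Thus
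\begin{equation}\label{goodtime}
t^{\sigma/2}W(t)\lesssim(\alpha\log T)^{-\sigma/2}.
\end{equation}
Let $\mathfrak e(\bn)$ be the integrand of \eqref{energy}. Then $\rd_t\mathfrak e(\bn)+\alpha|\btau|^2$ is the divergence of the flux
\[
\rd_j\bn\cdot\rd_t\bn+\frac\kappa2(\bn-\be_3)\cdot(\be_j\times\rd_t\bn)=O\big((|\nabla\bn|+|\bn-\be_3|^2)|\btau|\big),
\]
whose $L^1$ norm is $O(\|\btau\|_{L^2})$. Let $\tilde\chi=\chi(x/(A\sqrt t))$, centered at the fixed origin, with $A$ so large that $|X(t)|\le A\sqrt t/2$. Integrating over the times in $[0,t]$ gives
\[
\int(1-\tilde\chi)\,\mathfrak e(\bn(t))\le\int_{|x|\ge T^{1/4}}|\mathfrak e(\bn_0)|+CA^{-1}\alpha^{-1/2}.
\]
The difference $\mathfrak e(\bn)-\mathfrak e(\bh)$ obeys the bound \eqref{stress}. So $\int\tilde\chi\,(\mathfrak e(\bn(t))-\mathfrak e(\bh))\lesssim(A^\sigma t^{\sigma/2}W(t))^{1/2}$. Finally $\int(1-\tilde\chi)|\mathfrak e(\bh)|\lesssim A^{-2}$. As $E[\bn(T)]\le E[\bn(t)]$, \eqref{apriori} and \eqref{goodtime} yield
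\begin{equation}\label{damped}
\cE(\bxi(T))\lesssim A^{\sigma/2}(\alpha\log T)^{-\sigma/4}+A^{-1}\alpha^{-1/2}+\int_{|x|\ge T^{1/4}}|\mathfrak e(\bn_0)| .
\end{equation}
Letting $T\to\infty$ and then $A\to\infty$ shows that $\cE(\bxi(T))\to0$.

\subsection{Data in the energy space}\label{S3.7}

The following standard fact is proved in Section \ref{S5}.

\begin{lem}\label{L8}
If $\alpha>0$, $\bn_0-\bh\in C_c^\infty$ and $\eps$ is small in terms of $r$, then \eqref{LL} has a global classical solution with data $\bn_0$.
\end{lem}

Let $\bn_0$ be as in Theorem \ref{T1}. Mollify $\bn_0-\bh$, cut it off far away, add $\bh$ and project to the sphere, as in \cite{SU}. This gives data $\bn_0^l\to\bn_0$ in $\cM_4$ with $\bn_0^l-\bh\in C_c^\infty$. Take $\alpha_l=\alpha$ if $\alpha>0$, and $\alpha_l\downarrow0$ if $\alpha=0$. After decreasing $\eps_0$, the solutions $\bn^l$ of Lemma \ref{L8} satisfy \eqref{orb}, \eqref{decay} and \eqref{apriori} with $\eps_l\to\eps$.

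Thus $\bn^l$ is bounded in $L^\infty_{\rm loc}H^1_{\rm loc}$ and $\rd_t\bn^l$ is bounded in $L^2_{\rm loc}H^{-1}_{\rm loc}$. Along a subsequence, $\bn^l\to\bn$ in $C_{\rm loc}L^2_{\rm loc}$ and $X^l\to X$ locally uniformly. The divergence form of $\bn^l\times\btau^l$ shows that it converges to $\bn\times\btau$ in distributions. If $\alpha=0$, then $\alpha_l\btau^l\to0$ in $L^2_{t,x}$ by \eqref{apriori}. If $\alpha>0$, then $\btau^l=-\bn^l\times(\bn^l\times\btau^l)$ is bounded in $L^2_{t,x}$ and converges weakly to $\btau$. So $\bn$ is a weak solution. The bounds \eqref{orb}, \eqref{decay} and, for $\alpha>0$, \eqref{damped} pass to the limit by lower semicontinuity. This proves Theorem \ref{T1}.\qed

\begin{proof}[Proof of Corollary \ref{C1}]
At each time $t\in[1,T]$ at which the inequality in (i) fails, $W(t)\gtrsim\eps^2T^{-\gamma\sigma-\gamma'}$. By \eqref{decay}, these times have measure $O(T^{1-\sigma/2+\gamma\sigma+\gamma'})=O(T^{1-\gamma'})$.

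In (ii), the translations stay at bounded distance from $X(t)$, because the unit ball around $X(t)$ carries a fixed amount of Dirichlet energy. So $\{\bxi(t)\}$ is relatively compact. By (i), $\cE(\bxi(t_l))\to0$ along some sequence. Energy conservation gives $E[\bn]=E[\bh]$. Then $\bxi\equiv0$ by \eqref{apriori}, and $\dot X\equiv0$ by \eqref{Xdot}.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S4}

For $r\ge1$ there are $\omega\le0$ and a smooth $v\in\cX_0\cap L^4\cap L^\infty$ with
\[
Lv=\omega v,\qquad v\notin\C\la .
\]
If $r=1$, take $v=\la\bar z$, for which $A_1v=0$. This is an infinitesimal elliptic deformation within the family of \cite{BRS}. If $r>1$, the Hessian takes a negative value on some tangent field in $H^1$, by \cite[Section 3]{IS}. The lower-order coefficients of $L$ vanish at infinity, so its essential spectrum is $[0,\infty)$. Hence $L$ has a negative eigenvalue, and we take $v$ to be an eigenfunction.

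Let $\bphi_0$ be the tangent field with $[\bphi_0]=v$, and let $\bn_0^s=(\bh+s\bphi_0)/|\bh+s\bphi_0|$ for small $s>0$. Then $\cE(\bn_0^s-\bh)\lesssim s^2$. Suppose that there are weak solutions $\bn^s$ and paths $X^s$ satisfying \eqref{orb} and \eqref{decay}. By \eqref{orb}, along a sequence $s\to0$ the paths $X^s/s$ converge locally uniformly to some $Y$. Likewise $(\bn^s-\bh)/s$ converges weakly-$*$ in $L^\infty_{\rm loc}([0,\infty);\cX_0)$ to a tangent field $\bphi$.

By \eqref{quad}, the nonlinear terms in the equation for $\bn^s-\bh$ are $O(s^2)$ in distributions. So $u=[\bphi]$ solves $i\rd_tu=Lu$ with $u(0)=v$. The coefficients of $L+\Delta$ are bounded together with all their derivatives, so $e^{itL}$ preserves the Schwartz class. By duality the solution is unique, and $u=e^{-i\omega t}v$.

The recentered perturbations $\bxi^s/s$ converge weakly to $\bphi+Y\cdot\nabla\bh$. Hence \eqref{decay} and lower semicontinuity give
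\[
T\inf_{c\in\C}\|v+c\la\|_\sigma^2\le\int_0^T\|e^{-i\omega t}v+(Y_1+iY_2)\la\|_\sigma^2\,dt\le C'\,T^{1-\sigma/2}
\]
for all $T\ge1$. The infimum is positive, so this is impossible.\qed

\section{Appendix}\label{S5}

\subsection{The smoothing estimates}

\begin{proof}[Proof of Lemma \ref{L6}]
We have $\|\bxi\|_{L^2(U^*)}\lesssim\|\bxi\|_{L^4}\lesssim\delta^2$ and $\|\varrho_\delta\|_{L^2}\lesssim\delta^{-1}$. So $|\bbeta|\lesssim\delta$. For $s\le\delta$, the Poincar\'e inequality bounds the mean of $|\bn-\by(x)|$ over $B_s(x)$ by $C(s+\|\nabla\bxi\|_{L^2})\lesssim\delta$. Since $|\bn|=1$, (a) follows.

The expression in (d) equals
\[
\int\varrho_\delta(x-x')\big(\bh(x')-\bh(x)+\bxi(x')\big)\otimes\rd_j\bxi(x')\,dx' .
\]
By Young's convolution inequality, its norm is at most $C(\delta+\|\varrho_\delta\|_{L^2}\|\bxi\|_{L^2(U^*)})e_U^{1/2}$. This proves (d).

For the rest, choose $f\in H^1(\R^2;\R^3)$ such that $f-\bxi$ is constant on $U^*$ and $\|\nabla f\|_{L^2}^2\lesssim e_U$. As $\varrho$ is radial, the symbols of $\rd_sP_s$ and $s\Delta P_s$ at frequency $k$ are bounded by $C|k|\min(s|k|,(s|k|)^{-1})$. Plancherel's theorem gives (b).

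For (c), note that
\[
C_s(x)=\int\rd_j\varrho_s(x-x')\big(\bn(x')-\by(x)\big)\otimes\rd_j\bxi(x')\,dx' .
\]
Therefore $|C_s|\lesssim(1+s^{-1}p_s)\,q_s$ on $U$, where
\[
p_s(x)^2=s^{-2}\int_{B_s}|f(x+x')-f(x)|^2dx',\qquad q_s(x)^2=s^{-2}\int_{B_s(x)}|\nabla f|^2 .
\]
We have $\|q_s\|_{L^2}^2\lesssim e_U$ and $\|q_s\|_{L^\infty}^2\lesssim s^{-2}e_U$, so $\|q_s\|_{L^4}^2\lesssim s^{-1}e_U$. By Minkowski's inequality and the embedding $\dot H^{1/2}\subset L^4$,
\[
\int_0^\infty\|p_s\|_{L^4}^2\frac{ds}{s^2}\lesssim\int|k|\,|\hat f(k)|^2\int_0^\infty\min(1,s^2|k|^2)\frac{ds}{s^2}\,dk\lesssim e_U .
\]
Hence $\int_0^\delta s\|C_s\|_{L^2(U)}^2ds\lesssim\delta^2e_U+e_U^2$. Since $e_U\lesssim\eps^2\le\delta^2$, this proves (c).
\end{proof}

\subsection{Global solutions with damping}

\begin{proof}[Proof of Lemma \ref{L8}]
This is Struwe's argument \cite{Str}, as used for this model in \cite[Section 4]{DM}. For $\alpha>0$, \eqref{LL} is a quasilinear parabolic system for $\bn-\bh$. Its principal part is $(\alpha-\bn\times)\Delta$, and the matrix $\alpha-\bn\times$ has symmetric part $\alpha\,\mathrm{Id}$. The standard energy method (see \cite[Chapter 15]{Tay} and \cite[Section 4]{DM}) gives a local sphere-valued solution with $\bn-\bh$ in every $H^l$. The solution continues as long as $\int\|\nabla\bn\|_{L^\infty}^2dt$ is finite.

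By the definition of $\btau$, \eqref{apriori} and Ladyzhenskaya's inequality,
\[
\|\Delta\bxi\|_{L^2}\lesssim1+\|\btau\|_{L^2}+\|\nabla\bxi\|_{L^4}^2\lesssim1+\|\btau\|_{L^2}+\eps\|\Delta\bxi\|_{L^2}.
\]
The constant is independent of $\alpha$. For small $\eps$, it follows that $N_2=\|\Delta\bn\|_{L^2}$ is square integrable on bounded time intervals. Let $N_3=\|\nabla\Delta\bn\|_{L^2}$. Differentiate \eqref{LL} and pair with $\nabla\Delta\bn$. Since $\|\nabla\bn\|_{L^2}\lesssim1$, the Gagliardo--Nirenberg inequalities give
\begin{align*}
\frac12\frac d{dt}N_2^2+\alpha N_3^2&\lesssim N_3\big(\|\nabla\bn\|_{L^4}\|\nabla^2\bn\|_{L^4}+\|\nabla\bn\|_{L^6}^3+N_2+1\big)\\
&\lesssim N_2N_3^{3/2}+(1+N_2^2)N_3 .
\end{align*}
Thus $\frac d{dt}N_2^2+\alpha N_3^2\le C_\alpha(1+N_2^2)^2$. By Gronwall's lemma, $\nabla\bn\in L^2_tH^2_x\subset L^2_tL^\infty_x$ on bounded time intervals, and the solution is global.
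\end{proof}

\end{document}
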